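# The Monotone Depth of Connectivity in Planar Grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study monotone formulas for undirected $s$–$t$ connectivity in subgraphs of the $n\times n$ grid. We show that such formulas need depth $\Omega(\log^2 n)$ and size $n^{\Omega(\log n)}$, and both bounds are tight. Karchmer and Wigderson proved these bounds for subgraphs of the complete graph. To our knowledge, no superlogarithmic depth bound was known when the host graph is planar.

The same bounds follow for deciding the winner of Hex. Further, every graph of treewidth $w$ has two vertices whose connectivity needs monotone depth $\Omega(\log^2 w)$.

The proof determines the deterministic communication complexity of a discrete intermediate value theorem. Two players who each hold a sequence of integers, and who must find a place where the sequences cross, cannot beat binary search by more than a constant factor.

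## 1 Introduction

Connectivity is one of the basic test problems for parallel computation and for circuit lower bounds. We consider it inside a fixed host graph.

**Problem 1.1.** *Fix an undirected graph $H$ and two vertices $s,t$. Given one bit for each edge of $H$, saying whether the edge is present, decide if the present edges contain a path from $s$ to $t$.*

This defines a monotone Boolean function $\mathrm{Conn}_{H,s,t}$. If $H$ has $n$ vertices, repeated squaring of the adjacency matrix gives a monotone formula of depth $O(\log^2 n)$. Karchmer and Wigderson [KW90] showed that this is optimal when $H$ is complete. Their hard instances are paths that may jump between arbitrary vertices of successive layers, so the host graph is very far from planar.

The planar case is the problem of solving a maze, and it has a long history of its own [BK78, BLMS98, ABC+09]. Undirected grid reachability lies in logspace and is hard for $\mathsf{NC}^1$, but it is not known to be hard for logspace [ABC+09]. In particular, no reduction is known that carries the Karchmer–Wigderson bound to grids. The obvious attempt fails because two paths that cross in the plane become connected.

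Let $\mathrm{Grid}_n$ denote $\mathrm{Conn}_{H,s,t}$ for the $n\times n$ grid $H$ and two opposite corners $s,t$.

**Problem 1.2.** *Does $\mathrm{Grid}_n$ have monotone formulas of polynomial size? More precisely, what is its monotone depth?*

A monotone formula is the same thing as a series-parallel network of switches. So Problem 1.2 also asks whether every planar monotone switching network can be made series-parallel at polynomial cost.

**Convention** – Monotone formulas use AND and OR gates of fan-in two. Protocols are deterministic, their leaves are labelled with answers, and their cost is their depth. Logarithms are to base 2.

### 1.1 The sign change problem

A monotone formula for $\mathrm{Grid}_n$ lets a player holding a path and a player holding a cut find an edge where the two meet. We need this only when both objects are graphs of functions.

**Problem 1.3** ($\mathrm{IVT}_m$). *Alice holds $x\in\{0,\dots,m\}^m$ and Bob holds $y\in\{0,\dots,m\}^m$. Position $j\in\{1,\dots,m\}$ has sign $+$ if $x_j>y_j$, and sign $-$ otherwise. Position $0$ has sign $-$ and position $m+1$ has sign $+$. Find two consecutive positions with different signs.*

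A change in either direction is a valid answer. Binary search finds one with $O(\log^2 m)$ bits.

#### Known related results

The closest earlier work, besides [KW90], is the *fork game* of Grigni and Sipser [GS95]. There the players look for a place where two strings stop being equal. We use two ideas from their proof. The first is to follow the protocol on equal inputs, so that both players keep the same set of inputs. The second is to restore the density of this set by fixing one part of the input or projecting away another.

Lifting theorems give monotone depth bounds from gadgets such as indexing [RM99] or gadgets of small discrepancy [CFK+21]. The gadget in Problem 1.3 is greater-than. It has monochromatic rectangles of constant density, so these theorems do not apply. Rank methods give tight bounds for *directed* connectivity [PR18]. But they also bound monotone span programs [Gál01], and undirected connectivity has such programs of linear size [KW93].

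Assadi, Karpov and Zhang [AKZ19] proved a tradeoff between rounds and communication for a related problem about two intersecting curves. It gives no superlogarithmic bound when the number of rounds is unrestricted.

### 1.2 Our Results

We prove one result about communication and derive from it several results about formulas.

#### Finding a sign change

**Theorem 1.4.** *The deterministic communication complexity of $\mathrm{IVT}_m$ is $\Theta(\log^2 m)$.*

#### Monotone formulas

The next theorem settles Problem 1.2.

**Theorem 1.5.** *The monotone depth of $\mathrm{Grid}_n$ is $\Theta(\log^2 n)$, and its monotone formula size is $n^{\Theta(\log n)}$.*

**Corollary 1.6.** *The same bounds hold for deciding whether Black has won on a filled $n\times n$ Hex board.*

Grids occur as minors of all graphs of large treewidth. This extends the Karchmer–Wigderson theorem from complete graphs to all such graphs.

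**Corollary 1.7.** *Every graph $H$ of treewidth $w$ has vertices $s,t$ for which $\mathrm{Conn}_{H,s,t}$ has monotone depth $\Omega(\log^2 w)$. The connectivity functions of a minor-closed class of graphs have monotone formulas of polynomial size if and only if the class has bounded treewidth.*

**Remark** – In the fork game, a discarded part of the input can be made unequal in every position, and then it contains no answer. Here the players can compare their sums over an interval, which may already rule out that the interval is entirely positive. Our adversary therefore lets the discarded pieces take whatever signs they must, and keeps a hard subgame between any two of them. To force a sign on a piece, it uses a more significant digit of the numbers. It reuses these digits on the schedule of a binary counter, which keeps the numbers polynomially bounded.

### 1.3 Organization

Section 2 derives Theorem 1.5 and its corollaries from Theorem 1.4. Section 3 proves Theorem 1.4. The appendix proves some elementary facts about entropy.

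## 2 Monotone formulas over grids

### 2.1 Reduction from the sign change problem

**Lemma 2.1.** *Let $n>4m(m+1)$. If $\mathrm{Grid}_n$ has a monotone formula of depth $d$, then $\mathrm{IVT}_m$ has a protocol of cost $d$.*

*Proof.* Put $L=4m$ and consider the subgrid $[0,(m+1)L]\times[0,4m]$. Outside it, make one path from its far corner to $t$ present and all other edges absent. This leaves a formula of depth at most $d$ for connectivity between the opposite corners of the subgrid.

Set $x_0=y_0=y_{m+1}=0$ and $x_{m+1}=m$, which gives the two end positions their prescribed signs. Let $\alpha,\beta$ be the piecewise linear functions with
$$\alpha(jL)=4x_j,\qquad \beta(jL)=4y_j+2 .$$
The slope of $\alpha$ is at most 1 in absolute value.

Alice forms a path between the two corners. In step $c$ it moves from $(c,\lfloor\alpha(c)\rfloor)$ to $(c+1,\lfloor\alpha(c)\rfloor)$ and then, if necessary, to $(c+1,\lfloor\alpha(c+1)\rfloor)$. Every vertex $(c,h)$ of the path satisfies $|h-\alpha(c)|<2$.

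Bob gives $(c,h)$ the sign $+$ if $h>\beta(c)$, and $-$ otherwise. His graph consists of all edges whose ends have equal signs. The two corners have different signs, so his graph does not connect them.

The players now use the protocol of [KW90]. They walk down the formula, staying at a gate that accepts Alice's graph and rejects Bob's. Alice chooses the child at an OR gate and Bob at an AND gate. After at most $d$ bits they reach an edge of Alice's path whose ends have different signs.

This edge determines its step $c$. Let $j=\lfloor c/L\rfloor$, and suppose positions $j$ and $j+1$ had the same sign. Then either $\alpha-\beta\ge2$ throughout $[jL,(j+1)L]$, or $\alpha-\beta\le-2$ throughout. All path vertices in these columns would then have the same sign, a contradiction. So $j,j+1$ is a valid answer. ∎

*Proof of Theorem 1.5.* Apply Lemma 2.1 and Theorem 1.4 with $m=\Theta(\sqrt n)$ to get depth $\Omega(\log^2 n)$. A monotone formula of size $S$ has an equivalent monotone formula of depth $O(\log S)$ [Weg83], which gives the size bound. Repeated squaring gives both upper bounds. ∎

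### 2.2 Hex and graphs of large treewidth

*Proof of Corollary 1.6.* Two cells of a Hex board are adjacent when they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Represent the grid vertex $(a,b)$ by a black cell $(4a,4b)$. Represent each grid edge by the three cells between its ends, with the outer two black and the middle one given by the edge variable. Place this pattern in the interior of the board, join $s$ and $t$ to Black's two sides by straight black lines, and make all other cells white. Thus $\mathrm{Grid}_n$ is a restriction of Hex on any board of side at least $4n-1$. The upper bounds again follow by repeated squaring. ∎

*Proof of Corollary 1.7.* Chekuri and Chuzhoy [CC16] proved that, for an absolute constant $\delta>0$, every graph of treewidth $w$ has a square grid minor of side $\Omega(w^\delta)$. Setting an edge variable to 1 contracts the edge, and setting it to 0 deletes the edge. So Theorem 1.5 gives the first claim. It also shows that a minor-closed class of unbounded treewidth, which contains every grid, needs superpolynomial formulas.

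Conversely, an $n$-vertex graph of treewidth $w$ has a binary tree decomposition of width at most $3w+2$ and depth $O(\log n)$ [Bod88]. Add $s,t$ to all bags. For each bag, record which pairs of its vertices are connected by present edges lying in that bag or in bags below it. For bounded $w$, this table is a monotone function of boundedly many edge variables and entries of the children's tables. The total depth is $O(\log n)$. ∎

## 3 Hardness of finding a sign change

This section proves Theorem 1.4.

### 3.1 Measuring deficiency

All random variables are finite. Let $A$ take values in a specified set $\mathcal A$. For a tuple, this set is always the full product of the sets of its entries. Write $\iota(A\mid B)$ for the random variable
$$\log\big(|\mathcal A|\cdot\Pr[A=a\mid B=b]\big)\quad\text{evaluated at }(a,b)=(A,B),$$
and define
$$D(A\mid B)=\mathbb E\,\iota(A\mid B)=\log|\mathcal A|-H(A\mid B),$$
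$$D_\infty(A\mid B)=\log\Big(|\mathcal A|\sum_b\max_a\Pr[A=a,B=b]\Big).$$
These measure how far the Shannon entropy and the average min-entropy [DORS08] fall short of their maximum. The following facts are proved in the appendix.

**Lemma 3.1.**

(a) *We have $0\le D\le D_\infty$, and neither decreases when we condition on more variables. Moreover,*
$$D(A,A'\mid B)=D(A'\mid B)+D(A\mid A',B),\qquad D_\infty(A\mid A',B)\le D_\infty(A,A'\mid B).$$

(b) *Conditioning on an event of probability $p$ raises $D_\infty(A\mid B)$ by at most $\log(1/p)$. If $\iota(A\mid B)\le\theta$ on the event, the new value is at most $\theta+\log(1/p)$.*

(c) *For $\theta>0$,*
$$\Pr[\iota>D_\infty+\theta]\le2^{-\theta},\qquad \Pr[\iota<-\theta]\le2^{-\theta},\qquad \Pr[\iota>\theta]\le (D+1)/\theta .$$

(d) $\iota(A\mid B,E)=\iota(A\mid B)+\iota(E\mid A,B)-\iota(E\mid B)$.

A *copy of $E$ given $C$* is a variable $E'$ drawn afresh from the distribution of $E$ conditioned on $C$. This device is standard in proofs of information inequalities [ZY98].

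**Lemma 3.2.** *Let $E'$ be a copy of $E$ given $C$.*

(a) *If $C=(A,B)$, then $D(A\mid B,E,E')\le2D(A\mid B,E)$.*

(b) *Let $q\ge2$. If $E$ takes at most $q$ values for each value of $C$, then*
$$\Pr[E=E']\le\frac{\log q-H(E\mid C)+1}{\log q}.$$

*Proof.* For (a), conditional independence gives
$$I(A;E,E'\mid B)=H(E,E'\mid B)-2H(E\mid A,B)\le2I(A;E\mid B).$$
Hence $D(A\mid B,E,E')\le D(A\mid B)+2I(A;E\mid B)\le 2D(A\mid B,E)$.

For (b), Fano's inequality gives $H(E\mid C)=H(E\mid C,E')\le1+\Pr[E\ne E']\log q$. ∎

### 3.2 The hard inputs

Let $J$ be a large integer. Put $R=2^J-1$ and $\rho=\kappa2^J$, where the integer constant $\kappa$ is chosen below. The adversary will survive $R$ rounds of $\rho$ bits each. Terms $o(1)$ refer to $J\to\infty$. Put $\Lambda_0=2^{100\rho}$ and, for $1\le i\le J$,
$$G_i=12000\,i,\qquad b_i=3000\,i^2\,4^i,\qquad \Lambda_i=2^{\lceil\rho/i^2\rceil}.$$
We call the index $i$ a *tier*.

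**Words.** A *colour* of tier $i$ is a pair $(g,c)$ with $1\le g\le G_i$ and $1\le c\le b_i$. We call $g$ its *group*. Build a word $\Pi_i$ from the empty word as follows. For $g=G_i,G_i-1,\dots,1$, insert the list $(g,1)(g,2)\cdots(g,b_i)$ into every gap of the current word, including the ends. The length of $\Pi_i$ is $(b_i+1)^{G_i}-1=2^{O(i^2)}$.

Removing all occurrences of one colour $(g,c)$ cuts $\Pi_i$ into pieces, which we call *runs*. By construction:

> $(*)$ The first and last runs, which may be empty, contain no letter of group greater than $g$. Every other run contains exactly one such letter.

**The tree.** For $1\le r\le R$, let $i(r)$ be the position of the lowest 1 in the binary expansion of $r$, counting from 1. Form an ordered tree of depth $R$. A node at depth $r-1$ has tier $i(r)$, and its children are coloured by the successive letters of $\Pi_{i(r)}$. Leaves have tier 0.

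There are $2^{J-i}$ levels of tier $i$. So the logarithm of the number of leaves is at most $\sum_i2^{J-i}O(i^2)=O(2^J)$. Choose $\kappa$ so that there are at most $2^\rho$ leaves.

**Labels and values.** A leaf is labelled by an integer in $[0,\Lambda_0)$. An inner node of tier $i$ is labelled by a vector of integer *offsets* in $[0,\Lambda_i)$, one for each colour. The edge to a child carries the offset of that child's colour.

Put $\omega_0=1$ and $\omega_{i+1}=2^J\Lambda_i\omega_i$. The *value* of a leaf relative to an ancestor $v$ is the leaf's label plus the offsets on the path from $v$, where offsets of tier $i$ are multiplied by $\omega_i$. A value has at most $2^J$ terms, and $\sum_{h<i}(2^J\Lambda_h-1)\omega_h=\omega_i-1$. Therefore:

> $(**)$ The terms of tier less than $i$ in any value add up to a number in $[0,\omega_i)$.

In particular, all values are less than $\omega_{J+1}$, which is at most $2^{103\rho}$ for large $J$.

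**Games.** A *game at depth $r$* consists of a nonempty set of nodes at depth $r$, called *cells*, each with a left sign and a right sign. An input is a labelling of all subtrees rooted at cells.

Given inputs for Alice and Bob, a leaf has sign $+$ if Alice's value relative to its cell exceeds Bob's, and sign $-$ otherwise. Each cell then has a sequence of signs: its left sign, the signs of its leaves in order, and its right sign. The players must name a cell and a place where its sequence changes sign.

**Definition 3.3.** A *state* consists of a game, a random input $X$, and a protocol that is correct on every pair of inputs from the support of $X$. Its *deficiencies* are
$$a_j=D_\infty(X^{\le j}\mid X^{>j}),\qquad 0\le j\le J,$$
where a superscript selects the labels of the indicated tiers.

### 3.3 The adversary

The next lemma moves a state down one level. It resets the deficiencies of the lower tiers and raises the others by a controlled amount.

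**Lemma 3.4.** *Let $J$ be sufficiently large, $1\le r\le R$ and $i=i(r)$. Suppose a state at depth $r-1$ has $a_0\le2\rho$ and $a_j\le150\cdot4^j\rho$ for all $j$. Then there is a state at depth $r$, with a protocol of the same cost, whose deficiencies satisfy*
$$a'_j\le4^j\rho\quad(j<i),\qquad\qquad a'_j\le a_j+a_i+105\rho\quad(j\ge i).$$

We first deduce the theorem, and then prove the lemma in Section 3.4.

**Theorem 1.4** (restated). *The deterministic communication complexity of $\mathrm{IVT}_m$ is $\Theta(\log^2 m)$.*

*Proof.* Only the lower bound needs proof. Take the largest $J$ with $2^{103\rho}\le m$, so that $R\rho=\Theta(\log^2 m)$. Suppose $\mathrm{IVT}_m$ has a protocol of cost at most $R\rho$. Pad it so that it always uses exactly $R\rho$ bits.

Consider the game whose only cell is the root, with left sign $-$ and right sign $+$. The players can solve it by listing their leaf values and appending entries $x_j=1$, $y_j=0$ up to length $m$. Taking $X$ uniform gives a state at depth 0 in which all deficiencies are zero.

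Write $r=\sum_{h\ge1}r_h2^{h-1}$ in binary. We show by induction that for $0\le r\le R$ there is a state at depth $r$ of cost $(R-r)\rho$ with
$$a_j\le4^j\rho+110\rho\sum_{1\le h\le j}r_h4^h\qquad\text{for all }j. \tag{1}$$

Start with the state for $r-1$. Run its protocol on the pair $(X,X)$ for $\rho$ bits, and condition $X$ on a most likely transcript. The pairs that produce a given transcript form a rectangle. So the rest of the protocol is correct on every pair from the new support. By Lemma 3.1(b), each deficiency grows by at most $\rho$. Now $a_0\le2\rho$ and
$$a_j\le\big(2+110\cdot\tfrac43\big)4^j\rho\le150\cdot4^j\rho,$$
so Lemma 3.4 applies.

Let $i=i(r)$. In passing from $r-1$ to $r$, the binary digits below position $i$ change from 1 to 0, and digit $i$ changes from 0 to 1. For $j<i$, the lemma gives exactly (1). For $j\ge i$, put
$$S=110\rho\sum_{1\le h<i}4^h\le\tfrac{110}{3}4^i\rho,\qquad S_j=110\rho\sum_{i<h\le j}r_h4^h .$$
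The lemma gives
$$a'_j\le(4^j\rho+S_j+S+\rho)+(4^i\rho+S+\rho)+105\rho\le4^j\rho+S_j+110\cdot4^i\rho,$$
because $\frac{220}{3}+1+\frac{107}{4}<110$. This is (1).

At depth $R$ the cells are leaves and the protocol has cost zero. Its fixed answer says that a certain leaf has the sign opposite to a certain fixed sign. So this leaf has the same sign on all pairs from the support. On equal inputs that sign is $-$. Hence no pair gives $+$, and the label of the leaf is constant on the support. By Lemma 3.1(a), this forces $a_0\ge\log\Lambda_0=100\rho$. But (1) gives $a_0\le\rho$, a contradiction. ∎

### 3.4 Moving down one level

*Proof of Lemma 3.4.* Write $G,b,\Lambda$ for $G_i,b_i,\Lambda_i$. In this proof, a *child* means a child of a current cell.

Let $O$ be the offset vector of the first cell, and let $O_g$ be its part in group $g$. Replace the offset vector of every other cell by its difference from $O$ modulo $\Lambda$. This is a bijection on the labels of tier $i$, so it preserves all deficiencies. Write the resulting input as $X=(O,Y)$. If two inputs have the same differences, then their offsets of any given colour either agree in all cells or disagree in all cells.

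**Step 1: one colour from each group.** By Lemma 3.1(a),
$$\sum_g\sum_c D(O_{g,c}\mid O_{<g},Y)\le D(O\mid Y)\le a_i .$$
So we can choose $c_1,\dots,c_G$ with
$$\sum_gD(O_{g,c_g}\mid O_{<g},Y)\le \frac{a_i}{b}\le\frac{\rho}{20\,i^2}. \tag{2}$$
Let $U_g$ consist of the labels of tier less than $i$ in the subtrees rooted at children of colour $(g,c_g)$. Let $U=(U_1,\dots,U_G)$, and let $V$ be the rest of $Y$.

**Step 2: one group.** For $j<i$, put
$$D_{j,g}=D(U_g^{\le j}\mid U_g^{>j},U_{<g},V,O).$$
Conditioning on all of $U^{>j}$ can only increase these terms. The chain rule then gives
$$\sum_gD_{j,g}\le D(U^{\le j}\mid U^{>j},V,O)\le a_j .$$
By averaging, we can fix a group $g$ with
$$\sum_{j<i}\frac{D_{j,g}}{4^j\rho}\le\frac{150\,i}{G}=\frac1{80}. \tag{3}$$

Call the children of colour $(g,c_g)$ *free*. They will be the new cells. Call the children of colours $(h,c_h)$ with $h>g$ *absorbing*, and all other children *frozen*. Split $C=(O_{\le g},U_{\le g},V)$ into three parts:

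- $F$ consists of all labels in the free subtrees.
- $W$ consists of the leaf labels in the frozen subtrees. It has $N$ entries, where $1\le N\le2^\rho$.
- $T$ is the rest. It consists of $O_{\le g}$, the offset differences, the inner labels of the frozen subtrees, and the labels of tier at least $i$ in the absorbing subtrees.

**Step 3: a second set of offsets.** Let $E=O_{>g}$, and let $E'$ be a copy of $E$ given $C$. Let $\mathcal E_1$ be the event that $E$ and $E'$ differ at $(h,c_h)$ for every $h>g$.

For such $h$, the variable $C$ is a function of $(O_{<h},Y)$. Applying Lemma 3.2(b) to each of these entries and using (2), we get
$$\Pr[\text{not }\mathcal E_1]\le\frac{\rho/(20i^2)+G}{\log\Lambda}\le\frac1{20}+o(1).$$

Put $Z_0=(T,E,E')$. It determines offsets for Alice in all cells, using $E$, and offsets for Bob, using $E'$. Call a child *split* if the two offsets on its edge differ. Every split child has group greater than $g$. On $\mathcal E_1$, every absorbing child is split.

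In each cell, the free children cut the other children into runs. We give each run a sign.

- The first run gets the cell's left sign, and the last run gets its right sign.
- A run containing a split child gets the sign of Alice's offset minus Bob's at that child.
- Any other run gets $-$.

By $(*)$, this is well defined. Let $\sigma\in\{+1,-1\}^N$ assign to each frozen leaf the sign of its run. Note that $\sigma$ is a function of $Z_0$.

**Step 4: a second set of frozen leaf labels.** Partition the integer box $[0,\Lambda_0)^N$ into lines with direction $\sigma$. Each line has at most $\Lambda_0$ points. Its last point lies on one of $N$ faces of the box, so there are at most $N\Lambda_0^{N-1}$ lines.

Let $\ell$ be the line containing $W$, and let $W'$ be a copy of $W$ given $(F,Z_0,\ell)$. Let $\mathcal E_2$ be the event $W\ne W'$. By Lemma 3.2(a),
$$D(W\mid F,Z_0)\le2D(W\mid F,T,E)\le2a_0\le4\rho .$$
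Consequently,
$$H(W\mid F,Z_0,\ell)\ge N\log\Lambda_0-4\rho-\log(N\Lambda_0^{N-1})\ge95\rho .$$
Lemma 3.2(b) with $q=\Lambda_0$ gives $\Pr[\text{not }\mathcal E_2]\le\frac1{20}+o(1)$.

**Step 5: the new deficiencies.** Put $Z=(Z_0,W,W')$ and $\iota_j=\iota(F^{\le j}\mid F^{>j},Z)$.

First let $j<i$, so that $F^{\le j}=U_g^{\le j}$. Apply Lemma 3.2(a) to $W'$, noting that $\ell$ is a function of $(Z_0,W)$, and then apply it to $E'$. This gives
$$\mathbb E\,\iota_j\le2D(F^{\le j}\mid F^{>j},Z_0,W)\le4D(F^{\le j}\mid F^{>j},W,T,E)=4D_{j,g}.$$
Set $\theta_j=4^j\rho/2$. By Lemma 3.1(c) and (3),
$$\sum_{j<i}\Pr[\iota_j>\theta_j]\le\sum_{j<i}\frac{8D_{j,g}+2}{4^j\rho}\le\frac1{10}+o(1).$$

Now let $j\ge i$. Put $A=F^{\le j}$ and $B=(F^{>j},W,T,E)$, and let $Q$ be the first entry of $W'$. Given $(B,E')$, the variables $Q$ and $W'$ determine each other. Two uses of Lemma 3.1(d) give
$$\iota_j=\iota(A\mid B)+\iota(E'\mid A,B)-\iota(E'\mid B)+\iota(Q\mid A,B,E')-\iota(Q\mid B,E').$$
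We have the following bounds.

- By Lemma 3.1(a), $D_\infty(A\mid B)\le a_j$.
- Since $(A,B)$ is just $(C,E)$ and $E'$ is a copy given $C$, we have $D_\infty(E'\mid A,B)=D_\infty(E\mid C)\le a_i$.
- The fourth term never exceeds $\log\Lambda_0=100\rho$.

Set $\theta_j=a_j+a_i+104\rho$. Applying Lemma 3.1(c) with $\theta=\rho$ to every term but the fourth, we get $\Pr[\iota_j>\theta_j]\le4\cdot2^{-\rho}$. The sum of these probabilities over $j\ge i$ is $o(1)$.

Let $\mathcal E$ be the event that $\mathcal E_1$ and $\mathcal E_2$ hold and $\iota_j\le\theta_j$ for all $j$. It has probability at least $\frac45-o(1)$. Fix a value $z$ with $\Pr[\mathcal E\mid Z=z]\ge\frac12$. The events $\mathcal E_1$ and $\mathcal E_2$ depend only on $Z$, so they hold for $z$.

The new random input is $F$, conditioned on $Z=z$ and $\mathcal E$. Lemma 3.1(b), applied in the space conditioned on $Z=z$, gives $a'_j\le\theta_j+1$. This implies the claimed bounds.

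**Step 6: the new protocol.** The cells of the new game are the free children. The left and right signs of a free child are the signs of the two runs next to it.

Write $z=(\tau,e,e',w,w')$. The points $w,w'$ are distinct and lie on one line. Rename them $w_A,w_B$, in the order that makes $w_A-w_B$ a positive multiple of $\sigma$.

Let $f$ be in the support of the new input. Since $W'$ is a copy of $W$, the tuple $(F,W,T,E,E')$ takes both values $(f,w_A,\tau,e,e')$ and $(f,w_B,\tau,e,e')$ with positive probability. Since $E'$ is a copy of $E$, the support of $X$ therefore contains

- an input $x(f)$ with $(F,W,T,E)=(f,w_A,\tau,e)$, and
- an input $y(f)$ with $(F,W,T,E)=(f,w_B,\tau,e')$.

On inputs $f$ and $f'$, the players run the old protocol on $x(f)$ and $y(f')$. We check the signs of the leaves below each child.

1. *A free child.* The two offsets on its edge agree. So its leaves have the same signs as in the new game on $(f,f')$.
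2. *A split child.* The labels of tier at least $i$ in its subtree belong to $\tau$, so they agree. The offsets on its edge contribute a difference of absolute value at least $\omega_i$. By $(**)$, all its leaves have the sign of that difference, which is the sign of its run.
3. *Any other child.* It is frozen, because $\mathcal E_1$ holds. The offsets on its edge and in its subtree agree. Its leaf labels differ by a positive multiple of $\sigma$, so again all its leaves have the sign of its run.

Thus every run has constant sign, and the first and last runs agree with the end signs of their cell. So each sign change of the old game lies inside a free subtree or at one of its two ends, and it is a sign change of the new game. This correspondence does not depend on $f,f'$. Relabelling the leaves of the old protocol gives the required protocol. ∎

## 4 Concluding remarks

We have shown that planarity saves at most a constant factor in the monotone depth of undirected $s$–$t$ connectivity. Among minor-closed classes of host graphs, only those of bounded treewidth admit monotone formulas of polynomial size.

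Our argument says nothing about formulas with negations. It also needs the range of the values to be at least as large as the length of the sequences, because of the count of lines in Step 4. This leaves a question about long, narrow mazes. Does connectivity in the $w\times n$ grid need monotone depth $\Omega(\log w\cdot\log n)$ for all $2\le w\le n$?

## A Appendix

The facts in Lemma 3.1 are standard. We include their short proofs.

*Proof of Lemma 3.1.* Write $p(a,b)=\Pr[A=a,B=b]$. Then
$$\mathbb E\,2^{\iota}=|\mathcal A|\sum_{a,b}p(a,b)\,p(a\mid b)\le2^{D_\infty},\qquad \mathbb E\,2^{-\iota}\le1 . \tag{4}$$

(a) Nonnegativity, monotonicity and the chain rule for $D$ are the usual properties of Shannon entropy. Jensen's inequality and (4) give $D\le D_\infty$. A maximum of sums is at most the sum of the maxima, so further conditioning does not decrease $D_\infty$. The last inequality follows from
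$$\sum_{a'}\max_ap(a,a',b)\le|\mathcal A'|\max_{a,a'}p(a,a',b).$$

(b) Conditioning multiplies each joint probability by at most $1/p$. If $\iota\le\theta$ on the event, then every pair $(a,b)$ that survives had probability at most $2^\theta\Pr[B=b]/|\mathcal A|$. Summing over $b$ gives the claim.

(c) The first two bounds follow from (4) and Markov's inequality. For the third, note that $u\log(1/u)<1$ for $0<u\le1$. Taking $u=|\mathcal A|\,p(a\mid b)$ shows that the negative part of $\iota$ has expectation at most 1. So its positive part has expectation at most $D+1$, and Markov's inequality applies.

(d) This is Bayes' rule, $p(a\mid b,e)=p(a\mid b)\,p(e\mid a,b)/p(e\mid b)$. ∎
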